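# Null limit laws of the planar empirical Wasserstein distance: Gaussian and other smooth distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the $p$-Wasserstein distance between a planar distribution and its unsmoothed empirical measure. The result covers bivariate Gaussians for $1<p<2$, and smooth positive densities on bounded convex sets for all $1<p<\infty$. The relative fluctuations have order $1/\log n$. The limit is a weighted sum of centered $\chi^2$ variables, with weights determined by the operator $\operatorname{div}(\rho^{p/2}\nabla)$, where $\rho$ is the density. We also allow estimated parameters and obtain a consistent bootstrap test of bivariate normality.

## 1 Introduction

For probability measures $P,Q$ on $\mathbb R^d$ and $p\ge1$ let
$$W_p(P,Q)=\inf_\pi\Big(\int|x-y|^p\,d\pi\Big)^{1/p},$$
where $\pi$ ranges over the couplings of $P$ and $Q$. Let $P_n$ be the empirical measure of an i.i.d. sample $X_1,\dots,X_n$ from $P$. The basic distributional question behind Wasserstein goodness-of-fit tests is whether
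$$a_n\big(W_p(P_n,P)-b_n\big)\tag{1}$$
has a non-degenerate limit for suitable $a_n,b_n$.

On the line, quantile functions give an answer [7]. For continuous laws in dimension $d\ge2$, the general central limit theorem at rate $\sqrt n$ degenerates under the null hypothesis [8]. Rippl, Munk and Sturm [19] drew attention to this gap, and to the difficulty of the planar case. They obtained limit laws for Gaussian samples after replacing $P_n$ by a fitted Gaussian. Here we keep $P_n$.

**Limit laws in the plane.** For the densities $\rho$ described in Section 2 we prove that
$$\log n\,\Big(\frac{W_p(P_n,P)}{\mathbb EW_p(P_n,P)}-1\Big)\Rightarrow\frac{2\pi}{\int\rho^{1-p/2}}\sum_j\lambda_j(\gamma_j^2-1).$$
The $\gamma_j$ are independent standard normals, and the $1/\lambda_j$ are the non-zero eigenvalues of $-\rho^{-1}\operatorname{div}(\rho^{p/2}\nabla)$. So a linear operator governs the fluctuations, although for $p\neq2$ even infinitesimal transport is a nonlinear problem.

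**Comparison to known results.** The order $\sqrt{\log n/n}$ of the mean goes back to Ajtai, Komlós and Tusnády [1], and to Ledoux [14] for Gaussian samples with $p<2$. For uniform samples, the leading constant was found for $p=2$ in [3]. Armegioiu, Goldman, Grotto and Trevisan [5], building on [4], found it for bipartite matching on the torus with any finite $p$.

As to fluctuations, Ledoux [15] treated heat-smoothed empirical measures. Feng and Mordant [10] solved (1) for $p=2$ and the uniform law on the flat torus in dimensions two to four, and Feng [9] treated higher dimensions. We know of no earlier limit of the form (1) for a density in dimension $d\ge2$ when $p\ne2$, when the density is not uniform, or when the support has a boundary.

**Method.** We construct an approximate optimizer, one frequency shell at a time, whose duality gap is $(\log n)^{-1+o(1)}$ relative to the cost. This bound is still larger than the fluctuations. The main step shows that the gap changes by only $O((\log n)^{-1-c})$ when the large-scale noise is removed. Without that noise the cost is essentially deterministic.

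The Monge–Ampère flow that guides the construction is due to [5], as is the use of the Gaussian coupling [21] in this setting. Working scale by scale follows ideas from critical homogenization [16].

**Statistical applications.** The expansion remains valid for a data-dependent reference measure. This calibrates the test of normality based on the distance from $P_n$ to the fitted Gaussian; see [13] for tests of this kind.

Section 2 states the results, Section 3 gives the application, and Section 4 contains the proofs. Auxiliary facts are proved in two appendices.

## 2 Main results

### 2.1 Limit laws for the empirical Wasserstein distance

Let $P$ have density $\rho$ on $\Omega\subset\mathbb R^2$. We assume one of the following.

- *Bounded case.* $\Omega$ is bounded, open and convex, $\rho$ is the restriction of a smooth function that is positive on $\overline\Omega$, and $1<p<\infty$.
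- *Gaussian case.* $\Omega=\mathbb R^2$, $P$ is Gaussian with invertible covariance $\Sigma$, and $1<p<2$.

Put $I=\int_\Omega\rho^{1-p/2}$ and write $P(h)=\int h\,dP$. For $h\in L^2(P)$, let $u=Kh$ be the weak solution with $P(u)=0$ of
$$-\operatorname{div}(\rho^{p/2}\nabla u)=(h-P(h))\rho ,$$
with Neumann conditions in the bounded case. The operator $K$ is non-negative and Hilbert–Schmidt (Lemma B.1). Let $K(x,y)$ be its kernel and $(\lambda_j,\varphi_j)$ its orthonormal eigenpairs with $\lambda_j>0$. Set
$$U_n=\frac1n\sum_{i\ne j}K(X_i,X_j),\qquad \overline W_n=\mathbb EW_p(P_n,P).$$
The constant $c_p>0$ is defined in Lemma 2.3, and $c_2=1$.

**Theorem 2.1 (Null limit law).** *As $n\to\infty$,*
$$\log n\,\Big(\frac{W_p(P_n,P)}{\overline W_n}-1\Big)=\frac{2\pi}{I}U_n+o_P(1)\ \Rightarrow\ \frac{2\pi}{I}\sum_j\lambda_j(\gamma_j^2-1),$$
*and all moments of the left side converge. Moreover, for every $\alpha>0$,*
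$$\overline W_n=(c_pI)^{1/p}\sqrt{\frac{\log n}{4\pi n}}\,\Big(1+O\big((\log n)^{-1+\alpha}\big)\Big).$$

In particular, $n\log n\operatorname{Var}W_p(P_n,P)\to2\pi(c_pI)^{2/p}I^{-2}\sum_j\lambda_j^2$.

**Theorem 2.2 (Perturbed reference measure).** *Let $\mathcal H$ be a finite-dimensional space of polynomials of $P$-mean zero. Let $h_n\in\mathcal H$ be random and bounded in probability. Let $Q_n$ be random probability measures with*
$$\|dQ_n/dP-1-n^{-1/2}h_n\|_{L^p(P)}=O_P(1/n).$$
*Then*
$$\log n\,\Big(\frac{W_p(P_n,Q_n)}{\overline W_n}-1\Big)=\frac{2\pi}{I}\Big(U_n-2\sqrt n\,P_n(Kh_n)+P(h_nKh_n)\Big)+o_P(1).$$

*Remark 2.1 (Uniform laws).* For constant $\rho$ we have $K/I=|\Omega|^{-1}(-\Delta)^{-1}$. The limit then does not depend on $p$, and distances of different orders are asymptotically perfectly correlated.

*Remark 2.2 (Scope).* For Gaussians, $p<2$ is exactly the condition $I<\infty$. We do not treat Gaussians with $p\ge2$, the endpoints $p=1,\infty$, or two samples.

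### 2.2 The effective cost

The next function describes the cost of a mean displacement $z$ when a fraction $\tau$ of the scales is unresolved.

**Lemma 2.3.** *There is a smooth function $L$ on $(0,\infty)\times\mathbb R^2$, radial in $z$, with*
$$\partial_\tau L=\tfrac12\sqrt{\det\nabla^2L},\qquad L(0+,z)=|z|^p,\qquad L(s^2\tau,sz)=s^pL(\tau,z).$$
*With $R=(\tau+|z|^2)^{1/2}$, it satisfies*
$$\nabla^2L\asymp R^{p-2}\,\mathrm{Id},\qquad|\partial_\tau^i\nabla^jL|\le C_{ij}R^{p-2i-j}.$$
*We put $c_p=L(1,0)$. Then $\nabla^2L(1,0)=\kappa\,\mathrm{Id}$ with $\kappa=pc_p$.*

The function $L$ and the constant $c_p$ are those of [5]. Appendix A gives a construction that includes the derivative bounds.

## 3 Application: testing bivariate normality

In the Gaussian case let $\widehat P_n=N(\overline X_n,\widehat\Sigma_n)$ be the fitted law. Let $\psi_1,\dots,\psi_5$ be an orthonormal basis of the centered polynomials of degree at most two. Let $\mathbb G$ be the isonormal process on $L^2(P)$.

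**Corollary 3.1.** *The statistic $\log n\,\big(W_p(P_n,\widehat P_n)/\overline W_n-1\big)$ converges in law to*
$$\frac{2\pi}{I}\Big(\sum_j\lambda_j(\mathbb G(\varphi_j)^2-1)-2\sum_l\mathbb G(\psi_l)\mathbb G(K\psi_l)+\sum_{l,m}P(\psi_lK\psi_m)\mathbb G(\psi_l)\mathbb G(\psi_m)\Big).$$
*The test that rejects when $W_p(P_n,\widehat P_n)$ exceeds its parametric bootstrap $(1-\alpha)$-quantile has asymptotic level $\alpha$.*

*Proof.* Expanding the Gaussian likelihood ratio shows that Theorem 2.2 applies with $h_n=\sum_l\sqrt nP_n(\psi_l)\psi_l$. The limit is a non-constant element of the second Wiener chaos plus a constant, so it has no atoms.

The law $\widehat P_n$ is the image of $P$ under an affine map with linear part $\mathrm{Id}+O_P(n^{-1/2})$. Applying this map to an independent sample changes its test statistic by a factor $1+O_P(n^{-1/2})$. Hence the bootstrap statistic has the same limit, conditionally in probability. ∎

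## 4 Proofs of Theorems 2.1 and 2.2

### 4.1 Conventions and two auxiliary problems

We assume $0\in\Omega$, and that $P$ is centered in the Gaussian case. Measures are identified with their Lebesgue densities. Put $q=p/(p-1)$ and
$$\varepsilon=(\log n)^{-1/2},\quad\delta=\sqrt{\tfrac{\log n}{4\pi n}},\quad\Lambda=\log\tfrac1\varepsilon,\quad t=e^{\Lambda^{4/3}},\quad M=e^{\Lambda^{5/3}},\quad\ell=\lceil\Lambda^2\rceil .$$
For large $n$, each of $1/\varepsilon,\ t,\ M,\ 2^\ell,\ e^{\Lambda^{12}},\ n$ exceeds any fixed power of its predecessor.

We use the following terms, always uniformly in auxiliary parameters.

- A random variable is *tempered* if its $L^r$ norm is at most $\varepsilon^{-C_r}$ for each $r<\infty$.
- It is *negligible*, written $\mathcal N$, if each $L^r$ norm is $O(\varepsilon^D)$ for all $D$. For a tempered variable it suffices to check $r=1$.
- An event is *rare* if its indicator is negligible. Rare events may be discarded when comparing tempered variables.
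- $X\prec Y$ means that $(|X|-\varepsilon^{-\alpha}Y)_+$ is negligible for every $\alpha>0$. Among tempered variables this relation survives products, integrals, conditional expectations and sums of $\varepsilon^{-C}$ terms.
- A quantity is *tiny* if it is $O(M^{-c})$. It stays tiny when multiplied by $t^C$.

Define the seminorm
$$\|f\|_*=\sup\{f(\varphi):P(\varphi)=0,\ \|\nabla\varphi\|_{L^q(P)}\le1\}.$$
The Poincaré inequality in $L^q(P)$ gives $\|f\|_*\le C\|f/\rho\|_{L^p(P)}$. Also $\|\operatorname{div}(\rho v)\|_*\le\|v\|_{L^p(P)}$, with divergence understood in the weak Neumann sense.

Let $\theta\ge0$ be smooth and supported in the disc of radius $2$, with $\sum_{j\in\mathbb Z^2}\theta(\cdot-j)=1$. Put $\Omega_t=\{x\in\Omega:\rho(x)>1/t\}$. Keep only those $j$ for which the disc of radius $10/t$ about $j/t$ lies in $\Omega_t$, and set
$$\theta_j=\theta(t\,\cdot-j),\qquad\chi=\sum_j\theta_j,\qquad O=\{\chi=1\},\qquad dm=1_O\,\rho^{1-p/2}dx.$$
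Both $P(\Omega\setminus O)$ and $\int_{\Omega\setminus O}\rho^{1-p/2}$ are $O(t^{-c})$. For a signed measure $f$ put
$$\mathcal Rf=\chi f-\frac{f(\chi)}{P(\chi)}\chi P,\qquad\mathcal R'f=\chi f-\sum_j\frac{f(\theta_j)}{P(\theta_j)}\theta_jP .$$
Both operators annihilate $P$ and produce total mass zero. Fix $h\in\mathcal H$ and define
$$\mu=(1-\chi)P+\chi P_n,\qquad\nu=\mu-\mathcal R(P_n-n^{-1/2}hP),\qquad\nu'=\mu-\mathcal R'P_n,$$
$$F=\delta^{-p}W_p^p(\nu,\mu),\qquad F'=\delta^{-p}W_p^p(\nu',\mu).$$

The three measures have equal mass, and a bar will denote normalization. Outside an event of probability $O(n^{-D})$ for all $D$, Bernstein's inequality gives
$$\nu/\rho,\ \nu'/\rho=1+O(n^{-1/3})\quad\text{uniformly on }\Omega .\tag{2}$$
The measure $\nu'$ is always non-negative. We put $F=0$ if $\nu$ is not.

**Lemma 4.1.** *The variables $F$, $F'$ and $W_p(P_n,P)/\delta$ are tempered. Outside a rare event, and locally uniformly in $h$,*
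$$W_p(\bar\mu,P_n)+\|\bar\nu/\rho-1-n^{-1/2}h\|_{L^p(P)}\le\delta\mathcal N .$$

The proof is in Appendix B. Thus $F$ is essentially the cost of interest. In $F'$ the reference measure absorbs the large-scale noise.

### 4.2 The approximate optimizer

**The noise.** Place $\Omega_t$ in a torus $\mathbb T$ of side $\Lambda$. Put $\zeta=(P_n-P)/\delta$ and
$$\xi=1_{\Omega_t}\rho^{-1/2}(\zeta+\gamma_0P)+1_{\mathbb T\setminus\Omega_t}\xi^\circ .$$
Here $\gamma_0$ and $\xi^\circ$ are an independent Gaussian scalar and white noise, both of variance $4\pi\varepsilon^2$. Then $\mathbb E\xi(\varphi)^2=4\pi\varepsilon^2\|\varphi\|_2^2$, and
$$\frac{\mu-\nu}{\delta}=\mathcal R\big(\sqrt\rho\,\xi-\sqrt{4\pi}\,\varepsilon hP\big),\qquad\frac{\mu-\nu'}{\delta}=\mathcal R'(\sqrt\rho\,\xi).\tag{3}$$

Let $\Pi_i$ project onto the frequencies $k\in(2\pi/\Lambda)\mathbb Z^2$ with $|k|<M2^i$. Let $S_i$ be the shell $M2^{i-1}\le|k|<M2^i$. Put $\hbar=2\varepsilon^2\log2$ and $\tau_i=1-i\hbar$, and let $N$ be the last index with $\tau_N\ge\varepsilon^2\Lambda^{12}$. Then $\log(\sqrt n/2^N)\asymp\Lambda^{12}$.

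Zhai's theorem [21] concerns a normalized sum of $n$ centered i.i.d. vectors of norm at most $\beta$ in $\mathbb R^D$. It bounds the $W_2$ distance to the Gaussian with the same covariance by $5\beta\sqrt D(1+\log n)/\sqrt n$. Apply it to the empirical part of $\Pi_{N+\ell}\xi$ in the $H^{-1}$ norm, with $\beta\le C\sqrt t$ and $D\le C\Lambda^2M^24^{N+\ell}$. We obtain a Gaussian white noise $g$ of variance $4\pi\varepsilon^2$ such that
$$\mathbb E\|\Pi_{N+\ell}(\xi-g)\|^2_{H^{-1}}\le e^{-c\Lambda^{12}}.\tag{4}$$
By Bernstein's inequality, $\|\Pi_N(\xi-g)\|_{W^{-1,2p}}$ is tempered. By interpolation, its $W^{-1,p}$ norm is tiny outside a rare event. Let $\mathcal F_i$ be generated by $\Pi_ig$, with conditional expectation $\mathbb E_i$.

Let $f,f'$ be the right sides of (3) with $\xi$ replaced by $\Pi_0g$. Put
$$u=K(f/\rho),\qquad J_0=\rho^{(p-1)/2}\nabla u,\qquad\text{so that }-\operatorname{div}(\sqrt\rho J_0)=f .$$
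From now on, a prime marks the same construction started from $f'$, using the same $g$. Statements about one construction hold for both.

A unit vector in the range of $\Pi_0$ has supremum at most $CM$. Lemma B.1 with $s=1/M$ therefore shows that the Gaussian vector $J_0(x)$ has $L^2$ norm at most $C\varepsilon\log M$, for every $x\in\Omega$.

**The dual effective cost.** Let $H(\tau,\cdot)$ be the Legendre transform of $L(\tau,\cdot)$. As functions of $(\tau,a)$, define
$$Z=\nabla H,\qquad B=\nabla^2H,\qquad R=(\tau+|Z|^2)^{1/2}.$$
Then $R^{p-1}\asymp|a|+\tau^{(p-1)/2}$. Say that $\phi$ has *order* $\alpha$ if
$$|\partial_\tau^i\nabla_a^j\phi|\le C_{ij}R^{\alpha-2i-(p-1)j}\quad\text{for all }i,j.$$
By Lemma 2.3 and the chain rule, $H,Z,B,R$ have orders $p,1,2-p,1$. The matrices $R^{p-2}B$ lie well inside a fixed compact convex set $\mathcal K$ of positive definite matrices.

**The recursion.** For a constant positive definite matrix $B$ put
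$$\Phi_i(B,x)=\Lambda^{-1}\sum_{k\in S_i}\frac{g_k\exp(\mathrm ik\cdot x)}{k\cdot Bk},$$
where the $g_k$ are the orthonormal Fourier coefficients of $g$. Define $\Psi_i$ in the same way, with the extra factor $(k^\perp\cdot Bk)/|k|^2$. Then
$$B\nabla\Phi_i(B,\cdot)=\nabla\Phi_i(\mathrm{Id},\cdot)+\nabla^\perp\Psi_i(B,\cdot).\tag{5}$$

Let $A_i(x)$ be the supremum of $(M2^i)^{1-j}|\nabla_x^j\partial_B^l(\Phi_i,\Psi_i)|$ over $B\in\mathcal K$ and $j,l\le3$. Sobolev embedding in the variable $B$ bounds $A_i(x)^2$ by a quadratic form in $g$ of mean $O(\varepsilon^2)$. Together with Parseval's identity, this gives
$$\Pr(A_i(x)>\varepsilon r)\le Ce^{-cr^2},\qquad\int A_i^2\,dx\le CM^{-2}\sum_{k\in S_i}|g_k|^2.\tag{6}$$

For $x\in\operatorname{supp}\chi$ put $a_0=\kappa J_0$. Writing $\Delta a_i=a_i-a_{i-1}$, define for $1\le i\le N$
$$\Delta a_i=(\nabla\Phi_i)(B_i,x),\qquad\Delta J_i=B_i\Delta a_i,\qquad B_i=\begin{cases}\kappa^{-1}\mathrm{Id},&i\le\ell,\\ B(\tau_{i-\ell},a_{i-\ell}),&i>\ell.\end{cases}$$
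The delay $\ell$ makes $B_i$ nearly constant on the wavelength of the $i$-th shell.

Let $Z_i,R_i$ be the values of $Z,R$ at $(\tau_i,a_i)$. We have $|\Delta J_i|\le CA_i$ and $|\Delta a_i|\le CA_iR_{i-\ell}^{p-2}$, reading $R_{i-\ell}=1$ for $i\le\ell$. Since $R^{p-2}$ grows sublinearly in $a$ and $R_i\ge\varepsilon$,
$$\max_i(|a_i|+|J_i|)\le\Big(\varepsilon^{-1}+|a_0|+\sum_iA_i\Big)^C .\tag{7}$$
So these variables are tempered. We abbreviate $a=a_N$ and $J=J_N$.

For a coupling $\pi$ of $y\sim\nu$ and $x\sim\mu$, write
$$x-y=\delta\rho(y)^{-1/2}z,\qquad d\tilde\pi=\rho(y)^{-p/2}d\pi .$$
Its cost, divided by $\delta^p$, is $\int|z|^pd\tilde\pi$. Fields inside such integrals are evaluated at $y$.

**Lemma 4.2.** *The following hold outside a rare event.*

*(a) On $\operatorname{supp}\chi$ we have $|J|\le\varepsilon^{-C}$, and $\delta|\nabla J|$ is tiny. Moreover*
$$\frac{\mu-\nu}\delta=-\operatorname{div}(\chi\sqrt\rho J)+\chi\sqrt\rho\,(\xi-\Pi_N\xi)+\mathsf r,\qquad\|\mathsf r\|_*=\mathcal N.\tag{8}$$

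*(b) For every coupling of $\nu$ and $\mu$ with $\int|z|^pd\tilde\pi$ tempered, and for $\tilde a\in\{a,a'\}$,*
$$\int_O\tilde a\cdot(z-J)\,d\tilde\pi=\mathcal N.\tag{9}$$

*Proof.* (a) Nikolskii's inequality for trigonometric polynomials gives $\sup A_i\le C\|A_i\|_{L^{\log n}(\mathbb T)}$. By (6) we may therefore assume $\sup A_i\le\varepsilon^{-1}$ for all $i$. Interior elliptic estimates give $\|J_0\|_{C^2}\le M^C$ within distance $1/t$ of $\operatorname{supp}\chi$. A union bound over a net then gives $|J_0|\le1$ there.

Now (7) bounds $a_i$ and $J_i$ by $\varepsilon^{-C}$. Differentiating the recursion gives, by induction, for $j=1,2$,
$$|\nabla^ja_i|+|\nabla^jJ_i|\le M^C+\varepsilon^{-C}(M2^i)^j .$$
The induction closes because for $i>\ell$ this bound implies $|\nabla^ja_{i-\ell}|\le2^{-\ell/2}(M2^i)^j$. The latter also shows that, when $\Phi_i(B_i(x),x)$ or $\Psi_i(B_i(x),x)$ is differentiated, the term containing $\nabla B_i$ is tiny.

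Hence (5) gives $J-J_0=\nabla\Phi+\nabla^\perp\Psi$ up to a tiny error. Here $\Phi=\sum\Phi_i(\mathrm{Id},\cdot)$ and $\Psi=\sum\Psi_i(B_i,\cdot)$ are themselves tiny. With $\beta=\chi\sqrt\rho$,
$$-\operatorname{div}\big(\beta(\nabla\Phi+\nabla^\perp\Psi)\big)=\beta(\Pi_N-\Pi_0)g+\Phi\,\Delta\beta-\operatorname{div}(\Phi\nabla\beta-\Psi\nabla^\perp\beta).\tag{10}$$
The last two terms have tiny $*$-norm. The flux $(1-\chi)\sqrt\rho J_0$ contributes $\mathcal N$, because $\int_{\Omega\setminus O}|J_0|^p\rho^{1-p/2}=\mathcal N$. The $O(t^C)$ pairings $(\xi-\Pi_0\xi)(\sqrt\rho\,\theta_j)$ have standard deviation at most $t^C/M$. So (3) and (4) yield (8).

(b) We treat $\tilde a=a$; for $a'$ use the primed potential. First we regularize $u$.

- In the bounded case put $u_1(x)=u((1-2^{-\ell})x)$.
- In the Gaussian case let $u_1$ be $u-u(0)$ times a smooth cutoff between the radii $\Lambda$ and $\Lambda+1$.

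Interior estimates give $\|u_1\|_{C^2}\le2^{C\ell}$. Together with the pointwise moment bound on $J_0$, integrated along rays in the Gaussian case, they also give $\|\nabla(u-u_1)\|_{L^q(P)}=\mathcal N$. Let
$$\phi=\kappa u_1+\chi\rho^{(1-p)/2}\sum_i\Phi_i(B_i,\cdot)+\text{const},\qquad P(\phi)=0 .$$
By the proof of (a),
$$\|\nabla\phi-1_O\rho^{(1-p)/2}a\|_{L^q(P)}=\mathcal N,\qquad\|\phi\|_{C^1}\le2^{C\ell},\qquad\|\phi\|_{C^2}\le t^CM2^N.$$
Since $\delta2^N\le e^{-c\Lambda^{12}}$, we have $|\phi(y+\delta w)-\phi(y)-\delta\nabla\phi(y)\cdot w|\le\delta e^{-c\Lambda^{12}}|w|^{p\wedge2}$. Hölder's inequality then gives
$$\int_Oa\cdot z\,d\tilde\pi=\delta^{-1}(\mu-\nu)(\phi)+\mathcal N .$$
By (8), the right side is $\int a\cdot J\,dm+(\xi-\Pi_N\xi)(\beta\phi)+\mathcal N$.

It remains to bound the last pairing. Frequencies above $M2^{N+\ell}$ contribute at most $t^C2^{-\ell}$, by $H^2$–$H^{-2}$ duality. In the remaining band, (4) lets us replace $\xi$ by $g$. That part of $g$ is independent of $\phi$, so the pairing has conditional standard deviation at most $2^{C\ell-N}$. Together with (2), this proves (9). ∎

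### 4.3 Stability of the recursion

Put $e_i=J_i-Z_i$ and $V_i=a_i\cdot J_i-H(\tau_i,a_i)$, and let
$$V=\int V_N\,dm,\qquad\mathcal Q=\frac\kappa2\int(|J_0|^2-|J_0'|^2)\,dm .$$

**Proposition 4.3.** *There are $\eta=\varepsilon^c$ with $0<c<1$, and stopping times $T=T(x)$, such that:*

*(a) $e_i\prec\varepsilon$ and $\int R_i^{p-2}dm\prec1$.*

*(b) $\mathbb E[R_T^p;T\le N]\prec\varepsilon^2\eta^p$, and $R_i+R_i'\prec R_T$ on $\{T\le i\}$.*

*(c) On $\{T>N\}$ we have $|Z_N'-Z_N|\le C\eta R_N$ and $e_N'-e_N\prec\eta\varepsilon$.*

*(d) $V-c_pI\prec\varepsilon^2$ and $\mathbb E|V-V'-\mathcal Q|\prec\eta\varepsilon^2$.*

*Proof.* Let $\langle\cdot\rangle$ be the average over unit vectors $w$, and put $v(B)=w/(w\cdot Bw)$. Define
$$\sigma(B)=\langle(w\cdot Bw)^{-1}\rangle=(\det B)^{-1/2},\qquad\Gamma(B)=\langle v\otimes v\rangle=-\nabla\sigma(B)=\tfrac12\sigma(B)B^{-1}.$$
The covariance of $\nabla\Phi_i(B,x)$ and $\nabla\Phi_i(B',x)$ is a Riemann sum for $\hbar\langle v(B)\otimes v(B')\rangle$. On $\mathcal K\times\mathcal K$, the error and its derivatives are $O(\hbar/M)$.

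Let $\mathcal A=-\partial_\tau+\frac12\Gamma(B):\nabla_a^2$. Differentiating the dual equation $\partial_\tau H=-\frac12\sigma(B)$ gives
$$\mathcal AZ=0,\qquad\mathcal A\sigma=0.\tag{11}$$

*Step 1: slow variation.* Let $\mathcal E_i$ be the event that $|J_0|+|J_0'|\le\varepsilon\Lambda^3$ and $A_j\le\varepsilon\Lambda$ for all $j\le i$. Its complement is rare. Recall that $R_j\ge\varepsilon\Lambda^6$. By induction, on $\mathcal E_i$ each step changes $\log R$ by at most $C\Lambda^{-5}$. Consequently
$$R_j\asymp R_i,\qquad|a_j-a_i|\le C\varepsilon\Lambda^3R_i^{p-2}\qquad(0\le i-j\le\ell).\tag{12}$$

*Step 2: the stopping time.* Put $b_i=a_i'-a_i$, and let $T$ be the first $i\ge\ell$ with $|b_i|>\eta R_i^{p-1}$. We construct a Lyapunov function for $(a_i,b_i)$.

Write $\partial_b=b\cdot\nabla_a$. On functions of $(\tau,a,b)$, let $X$ be the derivative in the direction $(v,\partial_bv)$, and let
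$$\mathcal G\phi=-\partial_\tau\phi+\tfrac12\big\langle\nabla^2_{a,b}\phi\,[(v,\partial_bv)^{\otimes2}]\big\rangle .$$
Put $Y=b\cdot Bb=b\cdot\partial_bZ$. We claim that $\mathcal GY=0$. Indeed, $\mathcal Gb=0$ and $\mathcal G\partial_bZ=\partial_b\mathcal AZ=0$. The vector $Xb=\partial_bv$ is parallel to $w$. By the symmetry of $\nabla^3H$ we have $X(Bb)=\partial_b(Bv)$, which is orthogonal to $w$ because $w\cdot Bv=1$. So the cross term vanishes too.

For $b\ne0$ define
$$\mathcal G^Y\phi=Y^{-1}\mathcal G(Y\phi)=\mathcal G\phi+\langle X\log Y\cdot X\phi\rangle .$$
Note that $|X\log Y|\le C/R$. Put $s=|Z|^2/R^2$ and $r=(1-s)\sqrt s$. By (11), in the coordinates $(\tau,Z)$ the operator $\mathcal A$ equals $-\partial_\tau+\frac14\sigma B:\nabla_Z^2$. The matrix $\sigma B$ is uniformly elliptic with determinant one. Direct differentiation gives
$$R^2\mathcal As\ge1-Cr,\qquad R^2\langle(Xs)^2\rangle\asymp r^2 .$$
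Hence, for a large constant $\lambda$,
$$R^2\mathcal G^Ye^{\lambda s}\ge\lambda e^{\lambda s}(1-Cr+c\lambda r^2)\ge1 .$$
Also $|\mathcal G^Y\log(Y/R^p)|\le C/R^2$. For large $C_0$, the function $\phi=\log(Y/R^p)-C_0e^{\lambda s}$ therefore satisfies $\mathcal G^Y\phi\le-2/R^2$ and $|X\phi|\le C/R$. For small $\gamma>0$, it follows that $\Theta=Ye^{\gamma\phi}$ satisfies
$$\mathcal G\Theta\le-\gamma\Theta/R^2,\qquad\Theta\asymp R^p(|b|/R^{p-1})^{2+2\gamma}.\tag{13}$$
Choose $\eta=\varepsilon^{2\gamma/(p+2+2\gamma)}$.

We transfer (13) to the recursion. For $i\le\ell$ we have $b_i=b_0$. If $b_0=0$, the two processes coincide. On $\mathcal E_i\cap\{\ell<i\le T\}$,
$$|\Delta b_i|\le CA_i|b_{i-\ell}|/R_{i-1}.\tag{14}$$
By induction, $b$ changes by a relative amount $O(\Lambda^{-3})$ over $\ell$ steps.

Measure $\Delta a_i$ in units of $R^{p-2}$ and $\Delta b_i$ in units of $|b|/R$. By (12) and $\eta=o(1)$, their conditional covariance differs by $o(\hbar)$ from $\hbar\langle(v,\partial_bv)^{\otimes2}\rangle$, evaluated at step $i-1$. The truncation $A_i\le\varepsilon\Lambda$ is symmetric in $(g_k)_{k\in S_i}$. So it keeps the means zero and changes the covariance by $o(\hbar)$.

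The third-order Taylor remainder of $\Theta$ is $O(\Theta(\varepsilon\Lambda/R)^3)=o(\hbar\Theta/R^2)$. The strict inequality in (13) absorbs all these errors. Thus $\Theta_i1_{\mathcal E_i}$, stopped at $T$, is a supermartingale for $i\ge\ell$. This gives
$$\mathbb E[R_T^p;T\le N]\prec(\varepsilon/\eta)^{2+2\gamma}=\varepsilon^2\eta^p .$$

*Step 3: one-step expansions.* Let $i>\ell$ and $R=R_{i-1}$. Write $\Xi=\mathcal O(\varepsilon^jR^\alpha)$ if $\Xi\prec\varepsilon^jR^\alpha$, the primed version of this bound holds, and
$$(\Xi'-\Xi)1_{i\le T}\prec\eta\varepsilon^jR^\alpha .$$
This notation is compatible with sums, products and $\mathbb E_{i-1}$.

By (12) and (14), $\Delta a_j=\mathcal O(\varepsilon R^{p-2})$ for $i-\ell<j\le i$. A function of order $\alpha$, evaluated at a fixed convex combination of the states $(\tau_j,a_j)$ with $i-\ell\le j\le i$, is $\mathcal O(R^\alpha)$.

Let $\phi$ have order $\alpha$. Use Taylor's formula with integral remainder, and note that odd Gaussian moments vanish. This gives
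$$\Delta\phi_i=\nabla\phi\cdot\Delta a_i+\mathcal O(\varepsilon^2R^{\alpha-2}),$$
$$\mathbb E_{i-1}\Delta\phi_i=\hbar\big(-\partial_\tau\phi+\tfrac12\Gamma(B_i):\nabla^2\phi\big)+\mathcal O(\varepsilon^4R^{\alpha-4}),\tag{15}$$
with derivatives taken at step $i-1$.

Put $\tilde B=B(\tau_{i-1},a_{i-1})$, so that $\tilde B-B_i=\mathcal O(\varepsilon R^{1-p})$. Taking $\phi=Z$ and using (11),
$$\Delta e_i=\mathcal O(\varepsilon^2R^{-1}),\qquad\mathbb E_{i-1}\Delta e_i=\mathcal O(\varepsilon^3R^{-2}).\tag{16}$$
Next take $\phi=H$, and use $\mathbb E_{i-1}\Delta(a_i\cdot J_i)=\hbar\sigma(B_i)+\mathcal N$. The drift $\mathsf d_i=\mathbb E_{i-1}\Delta V_i$ is
$$\mathsf d_i=-\tfrac\hbar2\big[\sigma(\tilde B)-\sigma(B_i)-\nabla\sigma(B_i):(\tilde B-B_i)\big]+\mathcal O(\varepsilon^4R^{p-4})=\mathcal O(\varepsilon^4R^{p-4}).\tag{17}$$

*Step 4: the flux error.* For $i\le\ell$ we have $a_i=\kappa J_i\prec\varepsilon$, so $e_i\prec\varepsilon^2$. Since $\sum_i\varepsilon^2/\tau_i\le C\Lambda$, (16) and Burkholder's inequality give $e_i\prec\varepsilon$. Applied to the stopped difference, they give $(e_N'-e_N)1_{T>N}\prec\eta\varepsilon$. The other part of (c) follows from the definition of $T$.

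Burkholder's inequality also gives $J_i-J_j\prec\sqrt{\tau_j}$, simultaneously for all $j\le i$. Hence $R_i\prec R_j$. Since $R_T'\asymp R_T$ on $\mathcal E_N$, this completes (b).

*Step 5: spatial averages.* Let $\Xi_i$ be $V_i$ or $\sigma_i=\sigma(B(\tau_i,a_i))$. Given $\mathcal F_{i-1}$, the pair $(a_i,J_i)$ is affine in $(g_k)_{k\in S_i}$. By (6) and Cauchy–Schwarz, the gradient of $\int\Xi_i\,dm$ in these variables is at most $M^{-1}$ times a tempered variable. The Gaussian Poincaré inequality gives
$$\int(\Xi_i-\mathbb E_{i-1}\Xi_i)\,dm=\mathcal N.\tag{18}$$

Repeat the expansion (15) for $\sigma$, using (11) and the explicit bounds (12). It gives
$$\mathbb E_{i-1}\sigma_i\le(1+C\hbar\varepsilon\Lambda^3\tau_i^{-3/2})\sigma_{i-1}+\mathcal N .$$
The product of these factors is bounded. Since $\sigma\asymp R^{p-2}$, (18) completes (a).

Finally, $V_\ell-c_p\tau_\ell^{p/2}-\frac\kappa2|J_\ell|^2\prec\varepsilon^3$. The increments $J_\ell-J_0$ and $J'_\ell-J'_0$ coincide. Their $m$-integral against $J_0-J_0'$ is negligible, as in (18). Therefore
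$$\int V_\ell\,dm-c_pI\prec\varepsilon^2,\qquad\int(V_\ell-V_\ell')\,dm-\mathcal Q\prec\varepsilon^3 .$$
By (18), $V=\int V_\ell\,dm+\sum_{i>\ell}\int\mathsf d_i\,dm+\mathcal N$. By (17) and (a), the sum is $\prec\varepsilon^2$.

In the difference of the two sums, the terms with $i\le T$ contribute $\prec\eta\varepsilon^2$. For $i>T$, part (b) gives $|\mathsf d_i|+|\mathsf d_i'|\prec R_T^p\varepsilon^2/\tau_i$. These terms contribute $\prec\varepsilon^2\eta^p$ in expectation. This proves (d). ∎

### 4.4 Comparison of the two costs

**Proposition 4.4.** *We have $F-c_pI\prec\varepsilon^2$ and $F'-c_pI\prec\varepsilon^2$. For some $c>0$,*
$$\mathbb E|F-F'-\mathcal Q|\le\varepsilon^{2+c}.$$

*Proof.* Write $Z,R,e$ for the values at step $N$. Define
$$G(x,d)=|x+d|^p-L(\tau_N,x)-\nabla L(\tau_N,x)\cdot d,\qquad\omega(x,s)=(|x|+s)^{p-2}s^2 .$$
On $O$ we have $|z|^p=G(Z,z-Z)+a\cdot z-H(\tau_N,a)$. By (9), each coupling of tempered cost satisfies
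$$\int|z|^pd\tilde\pi=V+\int_OG(Z,z-Z)\,d\tilde\pi+\int_{\Omega\setminus O}|z|^pd\tilde\pi+\mathcal N.\tag{19}$$

*Step 1: a good coupling.* Fix $\alpha>0$. We construct a coupling with
$$|z-\chi J|\le\varepsilon^{1-2\alpha}+d_0,\qquad\|d_0\|_{L^p(\tilde\pi)}=\mathcal N.\tag{20}$$
Let $\varsigma_j$ be the uniform law on the centered disc of radius $s_j=(n\rho(j/t))^{-1/2}$, and let $\beta_j=\theta_j\sqrt\rho$. Put
$$\nu_1=(\mathrm{id}+\delta\chi\rho^{-1/2}J)_\#\nu,\qquad\mu_1=(1-\chi)P+\sum_j\varsigma_j*(\theta_jP_n).$$
Taylor's formula and the Poincaré inequality on a disc give
$$|\varsigma_j*(\beta_j\varphi)-\beta_j\,\varsigma_j*\varphi|\le t^Cn^{-1}\,\varsigma_j*(|\varphi|+|\nabla\varphi|).$$
The density $\varsigma_j*P_n$ has bounded moments, and $\varsigma_j*\sqrt\rho-\sqrt\rho=O(t^C/n)$ on $\operatorname{supp}\theta_j$. So $(\mu_1-\mu)/\delta$ equals $\sum_j\beta_j(\varsigma_j*\xi-\xi)$, up to a tiny $*$-norm.

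Put $\Xi_j=(-\Delta)^{-1}(\varsigma_j*\xi-\Pi_N\xi)$. The kernel of $\nabla\Xi_j$ is at most $C/(s_j+|y|)+CM2^N$. At a point of $\operatorname{supp}\theta_j$, each observation therefore contributes at most $C\varepsilon$ to $\nabla\Xi_j$. By Parseval's identity the variance is at most $C\varepsilon^2\Lambda^{12}$. Bernstein's inequality gives $\nabla\Xi_j\prec\varepsilon$, and similarly shows that $\Xi_j$ has tiny moments.

Now use (8), Lemma B.2(b), and the product rule as in (10). They give
$$\frac{\mu_1-\nu_1}{\delta}=-\operatorname{div}\sum_j\beta_j\nabla\Xi_j+\mathsf r,\qquad\|\mathsf r\|_*=\mathcal N .$$
Hence $\mu_1-\nu_1=-\delta\operatorname{div}(\rho v_1+\rho v_2)$, where
$$|v_1|\le\varepsilon^{1-\alpha}\rho^{-1/2}1_{\Omega_t},\qquad\|v_2\|_{L^p(P)}=\mathcal N .$$

Starting from $\nu_1$, follow the paths of Lemma B.2(a) until time $1-1/t$. Then pass to $\mu_1$, at distance at most $t^{-1/p}W_p(\nu_1,\mu_1)=\delta\mathcal N$. Finally collapse the discs to reach $\mu$.

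The length due to $v_2$ and to the middle move is $\delta\mathcal N$ in $L^p$. The remaining length is at most $C\delta\varepsilon^{1-\alpha}\log t$ times the largest value of $\rho^{-1/2}$ on the visited part of $\Omega_t$. If the whole route is shorter than $1/t$, that value is at most $C\rho(y)^{-1/2}$. Otherwise the remaining length, being at most $t^C\delta$, is smaller than the first length. This proves (20).

Insert (20) into (19). Lemma A.1(a) and Proposition 4.3(a) give $(F-V)_+\prec\varepsilon^2$, since $\alpha$ is arbitrary. From now on let $\pi$ be optimal. The lower bound in Lemma A.1(a) and (19) give
$$F-V\prec\varepsilon^2,\qquad\int_O\omega(Z,|z-Z|)\,d\tilde\pi\prec\varepsilon^2.\tag{21}$$
With Proposition 4.3(d), this proves the first assertion.

*Step 2: the gap hardly changes.* Move the starting point $y$ of $\pi$ to $y+\delta\chi\rho^{-1/2}(J-J')$. By (8), its primed version and Lemma B.2, the new marginal is within $\delta\mathcal N$ of $\nu'$ in $W_p$. Hence
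$$F'\le\int|z+1_O(J'-J)|^pd\tilde\pi+\mathcal N.$$
Apply (9) with $\tilde a=a'$ and subtract (19). With $d=z-Z$,
$$(F'-V')-(F-V)\le\int_O\big[G(Z',d+e'-e)-G(Z,d)\big]d\tilde\pi+\mathcal N.\tag{22}$$

At each point, let $s$ be the least number $s\ge\sqrt{\tau_N}$ such that
$$|Z'-Z|\le\sqrt\eta\,(|Z|+s),\qquad|e'-e|\le\sqrt\eta\,s .$$
By Proposition 4.3, $s\prec\varepsilon$ on $\{T>N\}$, and $|Z|+s\prec R_T/\sqrt\eta$ on $\{T\le N\}$. Thus
$$\omega(Z,s)\prec\varepsilon^2R^{p-2}+\eta^{-p/2}R_T^p1_{T\le N},\qquad\mathbb E\int\omega(Z,s)\,dm\prec\varepsilon^2 .$$
By Lemma A.1(b) and (21), the positive part of (22) has expectation at most $\varepsilon^{2+c}$. The same argument applies with the two problems exchanged. Proposition 4.3(d) finishes the proof. ∎

### 4.5 Variance of the auxiliary cost

**Proposition 4.5.** *$F'-\mathbb EF'$ is negligible.*

*Proof.* Put $W=\delta^pF'$. Always $W\le C\Lambda^p$. So in the Efron–Stein inequality we may discard events of probability $O(n^{-D})$, and assume (2) and $W\le n^{-1/3}$.

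We use the standard theory of strictly convex costs [11]. There is an optimal map $y\mapsto y^*$ from $\nu'$ to $\mu$. There are conjugate optimal potentials with $\varphi(x)+\psi(y)\le|x-y|^p$. They are locally Lipschitz, each interior point has a partner giving equality, and $|\nabla\psi|=p\,\mathsf z^{p-1}$ a.e., where $\mathsf z(y)=|y^*-y|$.

Put $\psi_j=P(\theta_j\psi)/P(\theta_j)$ and $\Upsilon=\sum_j\theta_j(\varphi+\psi_j)$. By duality, replacing $X_i$ by $X_i'$ lowers $W$ by at most $(\Upsilon(X_i)-\Upsilon(X_i'))/n$. The one-sided Efron–Stein inequality gives
$$\operatorname{Var}W\le\tfrac2n\,\mathbb E\big[P_n(\Upsilon^2)+P(\Upsilon^2)\big]+O(n^{-D}).\tag{23}$$

Let $D_j$ be the disc of radius $4/t$ about $j/t$, and let $D^\circ=\bigcup D_j$. We bound displacements by an argument in the manner of [6]. Suppose that $(x,y)$ gives equality and that one of the two points lies in $D^\circ$. Put $\varrho=|x-y|$ and $s=\min(\varrho/2,1/t)$. Let $o$ be the point of the segment at distance $s$ from that end.

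If some $\tilde y$ satisfied $|\tilde y-o|\le cs$ and $\mathsf z(\tilde y)\le cs$, cyclical monotonicity would give
$$\varrho^p\le(s+2cs)^p+(\varrho-s+2cs)^p .$$
This is false for small $c$. So $\mathsf z>cs$ a.e. on the disc of radius $cs$ about $o$, and hence
$$\varrho\le\varrho_0:=C(tW)^{1/(p+2)} .$$
For $x\in\operatorname{supp}\chi$ we also get $\varrho^p\le C\mathcal M(\mathsf z^p1_{D^\circ})(x)$, where $\mathcal M$ is the Hardy–Littlewood maximal operator.

For a.e. such $x$ and its partner $y$,
$$0\ge\varphi(x)+\psi(x)\ge\psi(x)-\psi(y)\ge-|x^*-y|^p\ge-(\mathsf z(x)+\varrho)^p .$$
The $L^2$ maximal inequality therefore gives
$$\int_{\operatorname{supp}\chi}(\varphi+\psi)^2dP\le C\int_{D^\circ}\mathsf z^{2p}dx\le Ct\varrho_0^pW .$$
For the empirical term in (23), use $\theta_jP_n\le\mu$ and $\varphi(y^*)=\mathsf z(y)^p-\psi(y)$. The mass arriving in $\operatorname{supp}\theta_j$ comes from $D_j$. Together,
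$$P_n(\Upsilon^2)+P(\Upsilon^2)\le C\sum_j\int_{D_j}(\psi-\psi_j)^2dP+Ct\varrho_0^pW .$$

The sum is at most $Ct^{-c}\|\nabla\psi\|_{L^q(P)}^2\le Ct^{-c}W^{2/q}$. For $q\ge2$ this is the Poincaré inequality on the discs. For $q<2$ we are in the bounded case, and it is the Poincaré–Sobolev inequality with $c=4-4/q$.

Since $F'$ is tempered and $1/n\le\delta^2$, (23) gives $\operatorname{Var}F'\le\varepsilon^{-C}(t^{-c}+t^C\delta^{4/(p+2)})$. ∎

### 4.6 Identification of the limit

Interpolating between the two bounds of Proposition 4.4, and using Proposition 4.5, we obtain
$$F=\mathbb EF'+\mathcal Q+o(\varepsilon^2)\quad\text{in every }L^r.\tag{24}$$
Moreover
$$\int|J_0|^2dm=\int_\Omega\rho^{p/2}|\nabla u|^2+\mathcal N=P\big((f/\rho)K(f/\rho)\big)+\mathcal N .$$

First let $h=0$. Write $f=\sqrt\rho\,\mathsf T_ng$ and $f'=\sqrt\rho\,\mathsf T_n'g$. Extended by zero, these operators are uniformly bounded on $L^2(\mathbb R^2)$. Testing on smooth functions shows that $\mathsf T_n^*$ converges strongly to the projection onto $L^2(\Omega)\ominus\sqrt\rho$, and that $\mathsf T_n'^*\to0$ strongly.

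With $\tilde K=\sqrt\rho K\rho^{-1/2}$, it follows that
$$\mathsf T_n^*\tilde K\mathsf T_n-\mathsf T_n'^*\tilde K\mathsf T_n'\to\tilde K\quad\text{in Hilbert–Schmidt norm}.$$
By (4) and the covariance of $\xi$, each fixed $\varphi\in L^2(P)$ of mean zero satisfies
$$(\Pi_0g)(\sqrt\rho\,\varphi)=\sqrt{4\pi}\,\varepsilon\sqrt n\,P_n(\varphi)+o_{L^2}(\varepsilon).\tag{25}$$

The $L^2$ norms of centered Gaussian quadratic forms, and of degenerate $U$-statistics such as $U_n$, are controlled by the Hilbert–Schmidt norms of their kernels. Truncate $K$ to finitely many eigenfunctions, apply (25), and remove the truncation. This gives
$$\varepsilon^{-2}(\mathcal Q-\mathbb E\mathcal Q)=2\pi\kappa\,U_n+o_P(1),\qquad U_n\Rightarrow\sum_j\lambda_j(\gamma_j^2-1).$$
All moments of the left side are bounded, by Gaussian hypercontractivity.

By Lemmas 4.1 and B.2(a), $F=\delta^{-p}W_p^p(P_n,P)+\mathcal N$. By Proposition 4.4, $\mathbb EF-c_pI\prec\varepsilon^2$. Expand the $p$-th root about $\mathbb EF$, and use (24) and $\kappa=pc_p$. This proves Theorem 2.1.

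For fixed $h$, the source $f$ changes by $-\sqrt{4\pi}\,\varepsilon\mathcal R(hP)$, while $F'$ does not change. Write $F_h$ for $F$. Then (24) and (25) give
$$\varepsilon^{-2}(F_h-F_0)+4\pi\kappa\sqrt n\,P_n(Kh)\to2\pi\kappa\,P(hKh)\quad\text{in probability}.$$
With probability tending to one, the left side is convex in $h$ on any given ball, because $\nu$ is affine in $h$. Pointwise convergence in probability of convex functions is uniform on compact sets [18]. We may therefore insert $h_n$. Lemmas 4.1 and B.2(a) replace $\bar\mu,\bar\nu$ by $P_n,Q_n$. This proves Theorem 2.2. ∎

## A The effective cost

*Proof of Lemma 2.3.* Consider
$$2\vartheta'=p-1-\vartheta^2+\vartheta(1-\vartheta^2)/s,\qquad\vartheta(0)=1 .$$
At $s=0$ this is a Briot–Bouquet equation with linear coefficient $-1$. Since $-1$ is not a positive integer, it has a unique analytic solution, and $\vartheta'(0)=(p-2)/4$. The interval between $1$ and $\sqrt{p-1}$ is invariant, so the solution is global.

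The difference $w=\vartheta-\sqrt{p-1}$ solves $w'=-\frac12(\vartheta+\sqrt{p-1})w+O(1/s)$. Hence $w=O(1/s)$. Inductively,
$$(\vartheta^{(j)})'=-(\vartheta+O(1/s))\vartheta^{(j)}+O(s^{-j-1}),$$
so $\vartheta^{(j)}=O(s^{-j-1})$.

Let $y>0$ solve $y'=y(\vartheta^2-1)/(2s)$, normalized by $y\sim ps^{p/2-1}$ at infinity. Then $y\asymp(1+s)^{p/2-1}$, and each derivative lowers the exponent in the upper bound by one. Put $U=(\vartheta+s)y/p$. The two equations give $U'=y/2$. Define
$$L(\tau,z)=\tau^{p/2}U(|z|^2/\tau).$$
The Hessian has eigenvalues $\tau^{p/2-1}y$ and $\tau^{p/2-1}\vartheta^2y$, and $\partial_\tau L=\frac12\tau^{p/2-1}\vartheta y$. This gives the equation, the initial value, the spatial bounds and $\kappa=y(0)=pc_p$. The bounds on time derivatives follow from the equation. ∎

**Lemma A.1.** *Let $G,\omega$ be as in Section 4.4, and let $s\ge\sqrt{\tau_N}$.*

*(a) $c\,\omega(x,|d|)-C\omega(x,s)\le G(x,d)\le C\omega(x,|d|+s)$.*

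*(b) If $\epsilon\le1/4$, $|x'-x|\le\epsilon(|x|+s)$ and $|d'-d|\le\epsilon s$, then*
$$|G(x',d')-G(x,d)|\le C\epsilon^{1\wedge(p-1)}\big(\omega(x,|d|)+\omega(x,s)\big).$$

*Proof.* For $r\ge1$, the ratio $\omega(x,rs)/\omega(x,s)$ lies between $r^{p\wedge2}$ and $r^{p\vee2}$.

(a) If $L(\tau_N,\cdot)$ is replaced by $|\cdot|^p$, then $G\asymp\omega(x,|d|)$. By Lemma 2.3, this replacement changes $G$ by at most $C\omega(x,\sqrt{\tau_N})(1+|d|/\sqrt{\tau_N})$. Superlinear growth of $\omega$ absorbs the term in $|d|$.

(b) Put $r=|d|+s$. If $r\le|x|/4$, then along the segment from $(x,d)$ to $(x',d')$,
$$|\nabla_xG|\le C|x|^{p-3}r^2,\qquad|\nabla_dG|\le C|x|^{p-2}r .$$
This gives the claim. Otherwise rescale to $r=1$. All arguments are then bounded, and $\nabla L(\tau,\cdot)$ is Hölder continuous on bounded sets with exponent $1\wedge(p-1)$, uniformly in $\tau\le1$. ∎

## B Some facts on the operator $K$ and on transport

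**Lemma B.1.** *$K$ is Hilbert–Schmidt. If $P(h)=0$ and $0<s<1/2$, then pointwise on $\Omega$,*
$$\rho^{(p-1)/2}|\nabla Kh|\le C\big(\log(1/s)\,\|h\|_{L^2(P)}+s\|\sqrt\rho\,h\|_\infty\big).$$

*Proof.* Let $\mathsf S_\tau$ be the (Neumann) semigroup of $\Delta+\frac p2\nabla\log\rho\cdot\nabla$. Put $f=\sqrt\rho\,h$ and $u_\tau=\mathsf S_\tau(\rho^{(1-p)/2}f)$. Then $\nabla Kh=\int_0^\infty\nabla u_\tau\,d\tau$. We claim that for $\tau\le1$,
$$\rho^{(p-1)/2}|u_\tau|\le C\tau^{-1/2}\|f\|_2,\qquad\rho^{(p-1)/2}|\nabla u_\tau|\le C\min\big(\tau^{-1}\|f\|_2,\ \tau^{-1/2}\|f\|_\infty\big),$$
and that $\rho^{(p-1)/2}|\nabla u_\tau|\le Ce^{-c\tau}\|f\|_2$ for $\tau\ge1$.

In the bounded case this follows from three standard facts on convex domains [20]. They are the spectral gap and, for $\tau\le1$, the bounds $\|\mathsf S_\tau\|_{L^1\to L^\infty}\le C/\tau$ and $|\nabla\mathsf S_\tau\phi|^2\le C\tau^{-1}\mathsf S_\tau\phi^2$.

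In the Gaussian case the transition density $k_\tau(x,\cdot)$ is Gaussian. Its mean is $x_\tau=e^{-p\tau\Sigma^{-1}/2}x$, and its covariance is comparable to $(\tau\wedge1)\mathrm{Id}$. Reversibility gives
$$\Big(\frac{\rho(x)}{\rho(y)}\Big)^{(p-1)/2}k_\tau(x,y)=k_\tau(x,y)^{1/p}k_\tau(y,x)^{1/q}\le\frac{C}{\tau\wedge1}\,e^{-c|y-x_\tau|^2/(\tau\wedge1)} .$$
Also $|\nabla_x\log k_\tau|\le Ce^{-c\tau}|y-x_\tau|/(\tau\wedge1)$. The claim follows.

Splitting the time integral at $s^2$ proves the gradient bound. For the Hilbert–Schmidt property, integrate $u_\tau$ over $\tau\le1$, and integrate $\nabla u_\tau$ over $\tau\ge1$ and along rays from $0$. Up to an additive constant, this gives $|Kh(x)|\le C(1+|x|)\rho^{(1-p)/2}\|h\|_{L^2(P)}$. It remains to note that $\int(1+|x|)^2\rho^{2-p}<\infty$. ∎

The Wasserstein bound in part (a) below is the inequality of Peyre [17] and Ledoux [14].

**Lemma B.2.** *(a) Let $\nu_0\ge\epsilon\rho$ and $\nu_1\ge0$ be densities with finite $p$-th moments and $\nu_1-\nu_0=-\operatorname{div}(\rho v)$, where $v\in L^p(P)$. Put $\nu_s=(1-s)\nu_0+s\nu_1$. On each interval $[0,s_0]$ with $s_0<1$ there are random paths with marginals $\nu_s$ and velocity $\rho v/\nu_s$.*

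*For any field $w$, the integral of $\rho|w|/\nu_s$ along these paths has $L^p$ norm at most $p\epsilon^{-1/q}\|w\|_{L^p(P)}$. In particular, $W_p(\nu_0,\nu_1)\le p\epsilon^{-1/q}\|\nu_1-\nu_0\|_*$.*

*(b) Let $v$ be supported in $\operatorname{supp}\chi$, with $\|v\|_\infty\le t^C$ and $\delta\|\nabla v\|_\infty$ tiny. Under (2), the measure $(\mathrm{id}+\delta v)_\#\nu$ has density at least $\rho/2$. It equals $\nu-\delta\operatorname{div}(\rho\tilde v)$, with $\|\tilde v-v\|_\infty$ tiny.*

*Proof.* (a) The paths are given by the superposition principle for the continuity equation [2, Theorem 8.2.1]. Since $\nu_s\ge(1-s)\epsilon\rho$, Minkowski's inequality bounds the norm by $\int_0^1((1-s)\epsilon)^{-1/q}ds\,\|w\|_{L^p(P)}$. By Hahn–Banach, one can choose $v$ with $\|v\|_{L^p(P)}=\|\nu_1-\nu_0\|_*$.

(b) Take $\rho\tilde v=\int_0^1(\mathrm{id}+s\delta v)_\#(v\nu)\,ds$ and use the change-of-variables formula. ∎

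*Proof of Lemma 4.1.* We use a dyadic decomposition, in the spirit of [12]. Divide $\Omega$ into base cells $Q$, each bi-Lipschitz to the unit square. Take $\Omega$ itself in the bounded case, and the unit lattice squares in the Gaussian case. On $Q$ the density varies by a factor at most $C_Q=Ce^{C\operatorname{dist}(0,Q)}$.

Call $Q$ *far* if $nP(Q)<1$. Otherwise subdivide it dyadically down to a level $k_Q$ with $4^{k_Q}\asymp nP(Q)$. Let $\mathsf E$ redistribute the mass of a measure proportionally to $P$ within each finest cell. Mass in far cells is redistributed proportionally to $P$ on all of $\Omega$.

Let $\mathsf k$ be a sub-Markov kernel with $P\mathsf k\le P$, and let $\mathsf m$ be the mass of $P\mathsf k$. We claim that for each $r$,
$$\Big\|W_p(P_n\mathsf k,\mathsf EP_n\mathsf k)+W_p(P\mathsf k,\mathsf EP\mathsf k)+\|\mathsf E(P_n-P)\mathsf k\|_*\Big\|_{L^r}\le C_r\frac{\log n}{\sqrt n}\Big(\mathsf m+\frac1n\Big)^{c_r}.\tag{26}$$

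Far cells occur only when $p<2$. Their $P$-mass is $n^{-1+o(1)}$. By Rosenthal's inequality, the same bound holds in $L^r$ for their contribution to $W_p^p$. This is at most $n^{-p/2-c}$.

For a subcell $E\subset Q$ of level $k\le k_Q$, and $r\ge2\vee p$, Rosenthal's inequality gives
$$\Big\|\frac{(P_n-P)\mathsf k(E)}{P(E)}\Big\|_{L^r}\le\frac{C_rC_Q2^k}{\sqrt{nP(Q)}}\Big(\frac{P\mathsf k(E)}{P(E)}\Big)^{1/r}.$$
Expand $\mathsf E(P_n-P)\mathsf k$ into its $O(\log n)$ martingale differences. At level $k\ge1$, the Poincaré inequality on cells gains a factor $C_Q2^{-k}$ in the $*$-norm. At level $0$ use the global Poincaré inequality.

For small $\alpha>0$ we have $\sum_QC_Q^CP(Q)^{1-(1+\alpha)p/2}<\infty$. Minkowski's and Hölder's inequalities therefore bound each level by $C_rn^{-1/2}\mathsf m^{c_r}$. The same estimates bound the first two terms of (26), since $\mathsf E$ moves mass in $Q$ by at most $C(nP(Q))^{-1/2}$. This proves (26).

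Each of $P_n,\mu,\nu'$ has the form $P_n\mathsf k+(P-P\mathsf k)$, and $\|\mathsf EP\|_*\le\delta$. By (26) and Lemma B.2(a), their normalizations lie within $\delta$ times a tempered variable of $P$. The bound for $\bar\nu$ follows from its definition and $P(\Omega\setminus O)=O(t^{-c})$. This proves temperedness.

Finally apply (26) to $\mathsf k(x,\cdot)=(1-\chi(x))\delta_x$. Let $\epsilon=t^{-c}$ with $c$ small. Outside a rare event, $P_n$ and $\mu$ are within $\epsilon\delta$ of
$$\chi P_n+\mathsf EP_n\mathsf k\qquad\text{and}\qquad\chi P_n+\mathsf EP\mathsf k ,$$
respectively, and these two measures differ by at most $\epsilon\delta$ in $*$-norm.

Add to each a multiple of $P$ of size comparable to $\epsilon$, so that their masses agree. After normalization, this moves each by at most $C\epsilon^{1/p}$ times its distance from $P$. Lemma B.2(a), applied to the absolutely continuous parts, puts the resulting measures within $C\epsilon^{1/p}\delta$ of each other. Hence $W_p(\bar\mu,P_n)\le\delta\mathcal N$. ∎
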